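\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times,bm,enumitem}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\gm}{{\mathbf G}_m}
\newcommand{\bpi}{\bm{\pi}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\fE}{{\mathfrak E}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
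\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Set-theoretic complete intersections in codimension two\\ and rational motivic homotopy}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, over a field that is not formally real, every local complete intersection of codimension two in an affine space of any dimension is the common zero set of two polynomials. In particular, this holds for all smooth codimension two subvarieties of complex affine space. The result answers the codimension two case of a question of M.P. Murthy over such fields, and extends the Ferrand--Szpiro theorem on space curves to all dimensions.

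More generally, we show that an irreducible codimension two local complete intersection in a smooth affine variety can be cut out by two equations if and only if its class in the Chow group is torsion. The proof combines the rational $\aone$-homotopy type of $SL_2$ with an explicit deformation of continued fractions.
\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section*{Introduction}
Let $k$ be a field, let $X$ be a smooth affine $k$-scheme of dimension $d$, and let $Y \subset X$ be a local complete intersection of codimension $n$, with ideal $I$. One calls $Y$ a \emph{set-theoretic complete intersection} if there are $n$ functions on $X$ whose common zero set is the underlying set of $Y$. In this paper we treat $n=2$. We show, with no restriction on $d$, that the only obstruction is the class of $Y$ in the Chow group with rational coefficients.

We first recall the history. In 1975, Murthy asked whether every local complete intersection in $\A^d_k$, for example every smooth subvariety, is a set-theoretic complete intersection \cite[p.~206]{Murthy}. For curves the answer is yes, by work of D. Ferrand and L. Szpiro when $d=3$ \cite{Ferrand,Szpiro} and of N. Mohan Kumar in general \cite{MohanKumar}. M. Boraty\'nski gave a positive answer in every dimension when the conormal bundle $I/I^2$ is trivial \cite{Boratynski}. The problem is therefore to put a non-reduced scheme structure on $Y$ that is again a local complete intersection and has trivial conormal bundle.

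The standard tool for this is Ferrand's doubling construction. In codimension two it requires a surjection from $I/I^2$ onto the dualizing sheaf of $Y$, and for smooth $Y \subset \A^d$ such a surjection can exist only if $2c_1(Y)^2=0$. This is automatic for curves, but not beyond. S. Bloch, Murthy and Szpiro treated surfaces in $\A^4$ over $\overline{\mathbb F}_p$ \cite{BMS}, and M.K. Das extended their result to surfaces in $\A^d$ over the same field \cite{Das}. A similar restriction appears in the holomorphic category: C. B\u{a}nic\u{a} and O. Forster showed that a closed $4$-dimensional submanifold of ${\mathbb C}^6$ is cut out by two entire functions when $c_1^2$ is torsion \cite{BanicaForster}; see \cite{Forster} for a survey. In the published literature known to us, Murthy's question is open in characteristic $0$ already for smooth surfaces in $\A^4$.

Recall that a field is \emph{not formally real} if $-1$ is a sum of squares in it. Algebraically closed fields, fields of positive characteristic, $p$-adic fields and totally imaginary number fields all qualify.

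\begin{thmintro}[See Corollary~\ref{cor:affine}]
\label{thmintro:affine}
Assume $k$ is not formally real. For every $d$, every local complete intersection of codimension $2$ in $\A^d_k$ is a set-theoretic complete intersection.
\end{thmintro}

Our point of departure is the work of A. Asok and J. Fasel \cite{AF}. They attach to $n$ generators of $I/I^2$ a class in a motivic cohomotopy set of $X$. For $d \leq 2n-2$, under mild hypotheses on $k$, they identify this set with the Euler class group of Bhatwadekar--Sridharan, which was designed to study the generation of $I$ itself by $n$ elements. When $n=2$, their range contains only points on surfaces. However, if only the radical of $I$ matters, one may raise equations to powers, which suggests that all torsion obstructions should disappear. Since the motivic sphere $\A^2 \setminus 0$ is rationally an Eilenberg--Mac Lane space \cite{AFH}, a single obstruction should remain, however large $d$ is. This is what we prove.

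\begin{thmintro}[See Theorems~\ref{thm:bundle} and \ref{thm:criterion}]
\label{thmintro:criterion}
Assume $k$ is not formally real, and $X$ is a smooth affine $k$-scheme of any dimension.
\begin{enumerate}[noitemsep,topsep=1pt]
\item If $E$ is a rank $2$ vector bundle on $X$, then the zero section is the zero set of two regular functions on the total space of $E$ if and only if $c_2(E) \in CH^2(X)$ is torsion.
\item If $Y \subset X$ is a local complete intersection of codimension $2$ and $[Y] \in CH^2(X)$ is torsion, then $Y$ is a set-theoretic complete intersection. The converse holds when $Y$ is irreducible.
\end{enumerate}
\end{thmintro}

\begin{remintro}
Theorem~\ref{thmintro:criterion} does not follow from obstruction theory alone. Two equations for $Y$ give a morphism $X \setminus Y \to \A^2 \setminus 0$. The scheme $X \setminus Y$ is not affine, so the theorems that represent $\aone$-homotopy classes by morphisms do not apply to it. Most of the paper is concerned with getting around this.
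\end{remintro}

\begin{remintro}
We do not settle Murthy's question in codimension $n \geq 3$, apart from the case in Corollary~\ref{cor:split}, nor over formally real fields. See Remark~\ref{rem:hypotheses} for the role of these hypotheses.
\end{remintro}

\subsubsection*{Overview}
Everything is deduced from the case of the zero section of a rank $2$ bundle with total space $\Spec R$. We choose $y \in R$ that cuts out a finite union of lines in each fiber. Clearing denominators in the first column of a ``loop'' $\gamma \in SL_2(R[1/y])$ gives two functions with no common zero where $y \neq 0$. We then deform $\gamma$ so as to remove the common zeros on the punctured lines as well. The deformation is constructed away from the zero section, and its ingredients have poles along it. On the other hand, it is a multiple of a section $\epsilon$ that vanishes along the zero section to an order $j$, which we can make large by changing $\gamma$. The point is to bound the poles independently of $j$. For large $j$ the deformed functions are then regular.

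Section~\ref{s:homotopy} extracts the necessary uniform bounds from $\aone$-homotopy theory. Section~\ref{s:deform}, which is elementary, constructs the deformation. Section~\ref{s:equations} applies both to a ring of sequences with bounded poles, and deduces the theorems above.

\subsubsection*{Note on related work}
Local complete intersection curves and surfaces in more general affine schemes have recently been studied by L. Mandal and Md.A. Zinna \cite{MandalZinna}. The main homotopical input to this paper is a theorem of Asok, Fasel and M.J. Hopkins \cite{AFH}. The proof of Proposition~\ref{prop:polynomial} adapts the argument of T. Vorst \cite{Vorst}, which rests on the patching methods of D. Quillen and H. Lindel. The construction in Section~\ref{ss:fraction} generalizes Ferrand's, which corresponds to a continued fraction of length one. The use of continued fractions was suggested by the work of G. Segal and C. Cazanave on spaces of rational functions \cite{Segal,Cazanave}.

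\subsubsection*{Notation/Preliminaries}
Rings are commutative, projective modules are finitely generated, and vectors are columns. We write $\be_1,\be_2$ for the standard basis, $E_{ij}$ for the $2 \times 2$ matrix units, and $e_{ij}(a) = 1 + aE_{ij}$. If $M$ is an invertible $A$-module, then $M^i$ is its $i$-th tensor power, and for $\epsilon \in M$ we write $(\epsilon)$ for the ideal $\epsilon M^{-1} \subset A$.

For an idempotent $\pi \in M_r(A)$ and $y \in A$, set $y^{\pi} := y\pi + (1-\pi)$. The letter $\vartheta$ always denotes an idempotent of rank $1$ in $M_2(A)$, and $L_\vartheta$ is its image. An invertible module is generated by two elements if and only if it is isomorphic to some $L_\vartheta$. This property passes to all tensor powers, positive or negative. We set
\[
\phi_\vartheta(y) := y\vartheta + y^{-1}(1-\vartheta) \in SL_2(A[1/y]),
\]
so that $\phi_\vartheta(y)^l = \phi_\vartheta(y^l)$.

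We write $[-,-]_{\aone}$ for morphisms in the Morel--Voevodsky $\aone$-homotopy category, $\bpi_i^{\aone}$ for homotopy sheaves, and $K(\Q(i),j)$ for the space representing the motivic cohomology group $H^j(-,\Q(i))$.

Over a Noetherian ring of dimension $d$ we use three classical facts \cite[Chapter IV]{Bass}. A projective module of rank $>d$ has a unimodular element (Serre). Stably isomorphic projective modules of rank $>d$ are isomorphic (Bass). A projective module of rank $r$ is generated by $r+d$ elements (Forster--Swan).

\section{Matrices up to rational homotopy}
\label{s:homotopy}
In this section, $k$ is a perfect field that is not formally real. Only Proposition~\ref{prop:twogenerators} and Theorem~\ref{thm:factor} are used later. Both concern arbitrary $k$-algebras. Since a field that is not formally real contains a perfect subfield with the same property (itself, or ${\mathbb F}_p$), perfectness will be no restriction in the applications.

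\subsection{The group $SL_2$ and the projective line}
We use the following two results. In the notation of \cite{AF}, $SL_2$ is the quadric $Q_3$, and the scheme of rank $1$ idempotents in $M_2$ is the quadric $Q_2$. The latter is $\aone$-weakly equivalent to $\pone$ by $\vartheta \mapsto L_\vartheta$.

\begin{thm}
\label{thm:inputs}
The following statements hold.
\begin{enumerate}[noitemsep,topsep=1pt]
\item \textup{(\cite{AHW2,AHW3}; see \cite[Theorem 1.1.1]{AF})} If $X$ is a smooth affine $k$-scheme and $i = 2,3$, then $[X,Q_i]_{\aone}$ is the set of morphisms $X \to Q_i$ modulo the equivalence relation generated by morphisms $X \times \aone \to Q_i$.
\item \textup{(\cite[Theorem 5]{AFH})} The fundamental class $SL_2 \to K(\Z(2),3)$ is a rational $\aone$-weak equivalence. Both sides being connected $h$-spaces, it induces isomorphisms on the sheaves $\bpi_i^{\aone} \otimes \Q$.
\end{enumerate}
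\end{thm}

\subsubsection*{Powers of matrices}
For a smooth affine $X$ and $g \in GL_r(X)$, let $\ch(g) \in H^3(X,\Q(2))$ be the weight $2$ component of the Chern character of $[g] \in K_1(X)$. This is natural in $X$, and $\ch(gg') = \ch(g) + \ch(g')$. If $y$ is a unit and $\pi$ is an idempotent, then $[y^\pi] = [\im \pi]\cdot[y]$ in $K_1(X)$. Hence
\begin{equation}
\label{eq:ch}
\ch(y^\pi) = c_1(\im \pi) \cdot [y], \qquad \ch(\phi_\vartheta(y)) = 2c_1(L_\vartheta)\cdot[y].
\end{equation}
The group $H^3(SL_2,\Q(2)) \cong \Q$ is spanned by the fundamental class. It is also spanned by $\ch(\id)$, because the tautological matrix generates $SK_1(SL_2) \cong \Z$.

\begin{lem}
\label{lem:telescope}
Let $l_1,l_2,\ldots$ be positive integers such that each positive integer divides almost all $l_i$. Let $T$ be the homotopy colimit of $SL_2 \to SL_2 \to \cdots$, where the $i$-th map is $g \mapsto g^{l_i}$. Any map $T \to K(\Q(2),3)$ that is non-zero on the first term is an $\aone$-weak equivalence. Moreover, for a smooth affine $X$:
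\begin{enumerate}[noitemsep,topsep=1pt]
\item every class in $H^3(X,\Q(2))$ has a positive multiple of the form $\ch(g)$ with $g \in SL_2(X)$;
\item if $g,g' \in SL_2(X)$ and $\ch(g) = \ch(g')$, then $g^l = g'^{\,l}$ in the group $[X,SL_2]_{\aone}$ for some $l \geq 1$.
\end{enumerate}
\end{lem}

\begin{proof}
The $l$-th power map induces multiplication by $l$ on homotopy sheaves, so $\bpi_i^{\aone}(T) = \bpi_i^{\aone}(SL_2) \otimes \Q$. Both $T$ and $K(\Q(2),3)$ are connected, so the first assertion follows from Theorem~\ref{thm:inputs}(2). The compatible classes $\ch(\id)/(l_1 \cdots l_{i-1})$ provide such a map. Since $X$ is compact, $[X,T]_{\aone}$ is the colimit of the sets $[X,SL_2]_{\aone}$ along the power maps. Points (1) and (2) follow from this and Theorem~\ref{thm:inputs}(1).
\end{proof}

\subsubsection*{Line bundles with two generators}
\begin{prop}
\label{prop:twogenerators}
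Let $A$ be a $k$-algebra and $M$ an invertible $A$-module. If $M \oplus M^{-1}$ is stably free, then $M^b$ is generated by two elements for some $b \geq 1$.
\end{prop}

\begin{proof}
For suitable $r$ and $r'$, the module $M$ is pulled back from the smooth affine scheme that classifies a rank $1$ idempotent in $M_r$, with image $M$, together with a basis of $M \oplus M^{-1} \oplus \mathcal O^{r'}$. We may thus assume that $X = \Spec A$ is smooth. Then $c_1(M)^2 = 0$.

For each $l$, the map $(t_0,t_1) \mapsto (t_0^l,t_1^l)$ induces an endomorphism $\psi_l$ of the $\aone$-fiber sequence
\[
\A^2 \setminus 0 \longrightarrow \pone \longrightarrow B\gm.
\]
Self-maps of $\A^2 \setminus 0 \simeq SL_2$ are classified by their degree in $GW(k)$ \cite{Morel}. For even $l$, the map $(t_0^l,t_1)$ has degree $\frac{l}{2}(1 + \langle -1 \rangle)$, so $\psi_l$ has degree $\frac{l^2}{2}(1 + \langle -1 \rangle)$. As $k$ is not formally real, $\langle -1 \rangle - 1$ is torsion. Therefore, for sufficiently divisible $l$, the map $\psi_l$ is homotopic to the $l^2$-th power map of $SL_2$.

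Take homotopy colimits along a sequence of such $l$ as in Lemma~\ref{lem:telescope}. Filtered colimits preserve fiber sequences, so we obtain a fiber sequence
\[
T \longrightarrow T' \longrightarrow K(\Q(1),2),
\]
where $T$ is as in that lemma and $T'$ is a colimit of copies of $\pone$. We have $H^4(\pone,\Q(2)) = 0$, and $\psi_l$ acts bijectively on $H^3(\pone,\Q(2)) = k^\times \otimes \Q$. The Milnor sequence gives $H^4(T',\Q(2)) = 0$. Hence $T' \to K(\Q(1),2)$ lifts to the homotopy fiber $F$ of the squaring map $K(\Q(1),2) \to K(\Q(2),4)$.

We claim that $T' \to F$ is an equivalence. The base $K(\Q(1),2)$ is connected, so by Lemma~\ref{lem:telescope} it is enough to see that the map of fibers $T \to K(\Q(2),3)$ is non-zero on $\A^2 \setminus 0$. The lift determines a class in $H^4(-,\Q(2))$ of the cofiber of $\pone \to B\gm$ that maps to $c_1^2 \neq 0$. This cofiber is the Thom space of a rank $2$ bundle on $B\gm$, so the class is a non-zero multiple of the Thom class. Its restriction to the fiber $\Sigma(\A^2 \setminus 0)$ is thus non-zero, and this restriction is adjoint to the map in question.

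Since $c_1(M)^2 = 0$, the class $c_1(M)$ lifts to $F \simeq T'$. By compactness, there is an element of $[X,\pone]_{\aone}$ that pulls $\mathcal O(1)$ back to a non-zero power of $M$. It is represented by a morphism $X \to Q_2$ by Theorem~\ref{thm:inputs}(1), which proves the result.
\end{proof}

\subsection{Null-homotopic matrices are polynomial}
A null-homotopic element of $SL_2(A)$ need not be a product of elementary matrices. The following weaker property will serve as a substitute.

\begin{defn}
Let $A$ be a $k$-algebra. A matrix $g \in SL_2(A)$ is \emph{polynomial} if $g = \beta(x)$ for some morphism $\beta: \A^m_k \to SL_2$ and some $x \in A^m$. We write $\mathrm{P}(A)$ for the set of polynomial matrices.
\end{defn}

The set $\mathrm{P}(A)$ is a subgroup that is functorial in $A$ and contains the elementary matrices. One can always arrange that $\beta(0) = 1$: replace $\beta$ by $\beta\cdot\beta(0)^{-1}$ times a product of elementary matrices in new variables, using that $SL_2(k)$ is generated by elementary matrices. It follows that $\mathrm{P}(A \times A') = \mathrm{P}(A) \times \mathrm{P}(A')$.

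\begin{prop}
\label{prop:polynomial}
If $X = \Spec A$ is smooth and $g \in SL_2(A)$ is trivial in $[X,SL_2]_{\aone}$, then $g$ is polynomial.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:inputs}(1), it suffices to prove the following: if $A$ is a regular domain essentially of finite type over $k$, and $g(T) \in SL_2(A[T])$ satisfies $g(0) = 1$, then $g(T) \in \mathrm{P}(A[T])$. We argue by induction on $\dim A$. For a field, use the Euclidean algorithm. In general, note that for any $\beta$ and $c \geq 0$, and all large $N$,
\begin{equation}
\label{eq:dilation}
\beta(H^{-c}X + H^N X')\,\beta(H^{-c}X)^{-1} \in SL_2(k[H,X,X']).
\end{equation}

\noindent{\bf Step 1.} We reduce to the case where $A$ is local. The elements $a \in A$ with $g(T+aT')g(T)^{-1} \in \mathrm{P}(A[T,T'])$ form an ideal, as one sees by substitution. Suppose $g$ becomes polynomial over $A_{\mathfrak m}[T]$. Then $g(T) = \beta(h^{-c}x(T))$ for some $h \notin \mathfrak m$ and $x(T) \in A[T]^m$, and by \eqref{eq:dilation} the ideal contains $h^{N+c}$. If this holds for all maximal ideals $\mathfrak m$, the ideal contains $1$, and we conclude by setting $T = 0$.
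\smallskip

\noindent{\bf Step 2.} Let $A$ be local of positive dimension. By Lindel's lemma \cite{Lindel} (see also \cite{Vorst}), there are a subring $B \subset A$, which is a local ring of an affine space over $k$, and a non-zero non-unit $h \in B$ with $B/hB = A/hA$. Thus $A = B + h^NA$ for all $N$, and $A \cap B_h = B$.

By induction, $g = \beta(x)$ with $x \in h^{-c}A[T]^m$. Write $x = h^{-c}x_1 + h^Nx_2$ with $x_1 \in B[T]^m$, $x_2 \in A[T]^m$ and $N$ as in \eqref{eq:dilation}. Then $g = g_2g_1$, where $g_2 \in \mathrm{P}(A[T])$ and $g_1 = \beta(h^{-c}x_1)$. The entries of $g_1$ lie in $A[T] \cap B_h[T] = B[T]$.

The matrix $g_1(0)$ is elementary because $B$ is local. Put $g_3(T) = g_1(T)g_1(0)^{-1}$, and let $f \in B^\times$ be a common denominator for its coefficients. As $g_3(0) = 1$, the matrix $g_3(fT)$ has entries in a polynomial ring over $k$. Substituting $T/f$ for $T$ shows that $g_3$ is polynomial. Hence so is $g$.
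\end{proof}

\subsection{A factorization with uniform bounds}
\begin{lem}
\label{lem:additive}
Suppose $X$ is smooth and affine, and $\gamma,\gamma_1,\gamma_2 \in SL_2(X)$ satisfy $\ch(\gamma) = \ch(\gamma_1) + \ch(\gamma_2)$. Then $\gamma_2^{-l}\gamma_1^{-l}\gamma^l$ is polynomial for all sufficiently divisible $l$.
\end{lem}

\begin{proof}
We work in the group $[X,SL_2]_{\aone}$. Lemma~\ref{lem:telescope}(2), applied to $\gamma_1\gamma_2\gamma_1^{-1}$ and $\gamma_2$, shows that some power $\gamma_2^a$ with $a \geq 1$ commutes with $\gamma_1$. Applied to $\gamma^a$ and $\gamma_1^a\gamma_2^a$, it shows that $\gamma^l = \gamma_1^l\gamma_2^l$ for all sufficiently divisible $l$. Now use Proposition~\ref{prop:polynomial}.
\end{proof}

In the next statement, what matters is that $\beta$ and $\nu$ depend only on $r$.

\begin{thm}
\label{thm:factor}
For every $r \geq 1$ there are morphisms $\rho: GL_r \to SL_2$ and $\beta: \A^m \to SL_2$, with $\beta(0) = 1$, and integers $l,\mu,\nu \geq 1$ with the following property. Let $A$ be a $k$-algebra, $y \in A$ and $g \in GL_r(A)$. Let $\pi \in M_r(A)$ and $\vartheta \in M_2(A)$ be idempotents such that $L_\vartheta^h \cong (\det \im \pi)^{\mu}$ for some $h \geq 1$. Then there are $x_1,\ldots,x_h \in A^m$ such that, in $SL_2(A[1/y])$,
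\[
\rho(y^\pi g) = \rho(g)\,\phi_\vartheta(y^{lh})\,\beta(x_1/y^\nu) \cdots \beta(x_h/y^\nu).
\]
\end{thm}

\begin{proof}
By Lemma~\ref{lem:telescope}(1), there are $\rho_0: GL_r \to SL_2$ and $\mu \geq 1$ with $\ch(\rho_0) = 2\mu\ch(\id)$. Consider two smooth affine schemes. The first, $X_1$, classifies triples $(g,\pi,\vartheta)$ together with an isomorphism $L_\vartheta \cong (\det \im \pi)^\mu$. The second, $X_2$, classifies triples $(\vartheta,\vartheta',\vartheta'')$ together with an isomorphism $L_{\vartheta''} \cong L_\vartheta \otimes L_{\vartheta'}$. Let $y$ be the coordinate on $\gm$. By \eqref{eq:ch}, we have
\begin{align*}
\ch(\rho_0(y^\pi g)) &= \ch(\rho_0(g)) + \ch(\phi_\vartheta(y)) && \text{on } X_1 \times \gm,\\
\ch(\phi_{\vartheta''}(y)) &= \ch(\phi_\vartheta(y)) + \ch(\phi_{\vartheta'}(y)) && \text{on } X_2 \times \gm.
\end{align*}
Choose $l$ so that Lemma~\ref{lem:additive} applies to both equations, and put $\rho = \rho_0^l$. We obtain identities
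\[
\rho(y^\pi g) = \rho(g)\phi_\vartheta(y^l)\beta(x/y^\nu), \qquad \phi_{\vartheta''}(y^l) = \phi_\vartheta(y^l)\phi_{\vartheta'}(y^l)\beta(x'/y^\nu),
\]
where $x$ and $x'$ are regular on $X_1 \times \aone$ and $X_2 \times \aone$. One morphism $\beta$ with $\beta(0) = 1$ serves for both, since two such morphisms can be multiplied in separate variables.

Now take data as in the statement. Choose $\vartheta_1 = \vartheta,\vartheta_2,\ldots,\vartheta_h$ with $L_{\vartheta_i} \cong L_\vartheta^i$. Specializing the second identity to $(\vartheta,\vartheta_i,\vartheta_{i+1})$ for $1 \leq i < h$ gives
\[
\phi_{\vartheta_h}(y^l) = \phi_\vartheta(y^{lh})\beta(x_1/y^\nu)\cdots\beta(x_{h-1}/y^\nu).
\]
Specializing the first to $(g,\pi,\vartheta_h)$ finishes the proof.
\end{proof}

\section{Deforming loops}
\label{s:deform}
In this section, $k$ is any field. We deform a loop of the shape found in Theorem~\ref{thm:factor}, in the direction of a section $\epsilon$ of a line bundle, so that its first column has a pole of constant order along $y=0$ wherever $\epsilon \neq 0$. Section~\ref{ss:elementary} shows how to insert a polynomial matrix into a single elementary matrix. Section~\ref{ss:fraction} assembles these into a continued fraction; the outcome is Theorem~\ref{thm:deform}.

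\subsection{Deforming an elementary matrix}
\label{ss:elementary}
\begin{lem}
\label{lem:U}
Let $\beta: \A^m \to SL_2$ be a morphism, and let $X,X'$ be $m$-tuples of variables. There are an odd integer $p \geq 1$ and a matrix $U \in SL_2(k[X,X',T,Z])$ such that:
\begin{enumerate}[noitemsep,topsep=1pt]
\item $U \equiv e_{21}(Z^p) \pmod T$;
\item $U \equiv \beta(X + T^pX')\beta(X)^{-1} \pmod Z$;
\item $U - Z^pE_{21}$ has degree $<p$ in $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
As in Nagata's proof of Noether normalization, choose positive weights $w_i$ for which the monomials occurring in $\beta$ have distinct weights. The leading coefficient in $Z$ of $\beta(X_1 + Z^{w_1},\ldots,X_m + Z^{w_m})$ is then a non-zero matrix with entries in $k$. Say its $(i,j)$ entry is $\lambda^{-1} \neq 0$.

One of $e_{21}(\lambda Z)$ and $e_{21}(\lambda Z)e_{12}(Z)$ has leading coefficient $\lambda E_{2i}$, and one of $e_{12}(Z)$ and $e_{21}(Z)e_{12}(Z)$ has leading coefficient $E_{j2}$. Multiplying by these on the left and on the right, we get $G(X,Z) \in SL_2(k[X,Z])$ with $G(X,0) = \beta(X)$ and with leading term $Z^cE_{22}$ for some $c$. The leading term of $G^{-1}$ is $Z^cE_{11}$. Put $p = 2c+1$, and
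\[
G_0 = G(X,Z/T), \qquad G_1 = G(X+T^pX',Z/T), \qquad U = G_1\,e_{21}(T^{2c}Z)\,G_0^{-1}.
\]
Then
\[
U = G_1G_0^{-1} + Z\,(T^cG_1)\,E_{21}\,(T^cG_0^{-1}).
\]
The first summand is $1$ plus $T^p$ times a polynomial of degree $\leq 2c$ in $Z/T$ with coefficients in $M_2(k[X,X',T])$. It is therefore polynomial, congruent to $1$ modulo $T$, and of degree $<p$ in $Z$. The second summand is polynomial. Both its leading term in $Z$ and its reduction modulo $T$ equal $Z^pE_{22}E_{21}E_{11} = Z^pE_{21}$. This proves (1) and (3), and (2) follows by setting $Z=0$.
\end{proof}

\subsection{A twisted continued fraction}
\label{ss:fraction}
\begin{thm}
\label{thm:deform}
Let $\beta: \A^m \to SL_2$ be a morphism with $\beta(0) = 1$, and let $\nu \geq 1$. There are integers $p,n_0 \geq 1$ with the following property. Suppose $n \geq n_0$ is divisible by $p$, $h \geq 1$ and $s \geq 4h$. Let $A$ be a $k$-algebra, $y \in A$, $M$ an invertible $A$-module generated by two elements, and $\epsilon \in M$. There is an idempotent $\vartheta \in M_2(A)$ with $L_\vartheta \cong M^{-ps(s+1)}$ such that, for all $x_1,\ldots,x_h \in A^m$, there exist $\Gamma \in SL_2(A[1/y])$ and $v \in A^2$ satisfying:
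\begin{enumerate}[noitemsep,topsep=1pt]
\item $\Gamma \equiv \phi_\vartheta(y^n)\beta(x_1/y^\nu)\cdots\beta(x_h/y^\nu)$ modulo $(\epsilon)$;
\item $v = y^{(2s+1)n}\,\Gamma\be_1$ in $A[1/y]^2$;
\item every prime ideal of $A$ that contains $y$ and both entries of $v$ contains $(\epsilon)$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:U} to the morphism $(X_0,X) \mapsto e_{12}(X_0)\beta(X)$ on $\A^{1+m}$. This gives $p$ and $U$. Choose $n_0$ with $2n_0/p > \nu \deg U$, where $\deg U$ is the total degree.

The conclusions are preserved by ring homomorphisms, so we may work with universal data. Let $A_0$ be the coordinate ring of $Q_2$, and let $M$ be the image of the universal idempotent, generated by its columns $t_0,t_1$. Let $A$ be the polynomial ring over $\Sym_{A_0}(M^{-1})$ in $y$ and the entries of the $x_i$, and let $\epsilon$ be the tautological section. We will construct $\vartheta$ over $A_0$, so it will not depend on the $x_i$. The rings $A$, $A/(y)$ and $A/(\epsilon)$ are domains containing $A_0$. Hence congruences modulo $y$ or $(\epsilon)$ may be checked over the fraction field of $A_0$.
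\smallskip

\noindent{\bf Step 1.} \emph{The coefficients.} Put $d_i = \lfloor i^2/4 \rfloor$, so that $2d_i - d_{i-1} - d_{i+1}$ is $-1$ for odd $i$ and $0$ for even $i$. We construct sections $\delta_i \in M^{d_i}$ over $A_0$, for $0 \leq i \leq 2s+1$, whose zero loci $D_i$ are disjoint from each other and from the zero locus of $t_0$. Set $\delta_0 = \delta_1 = 1$. Given the earlier sections, use the Chinese remainder theorem to choose $\delta_i$ with
\begin{align*}
\delta_i &\equiv t_1^{d_i} \pmod{t_0},\\
\delta_i &\equiv t_0^{d_i} \pmod{\delta_j} && \text{for } j<i,\ j \neq i-2,\\
\delta_i &\equiv -\delta_{i-4}\delta_{i-1}^2\delta_{i-3}^{-2} \pmod{\delta_{i-2}^p} && \text{if } i \geq 4.
\end{align*}
Each right hand side is a generator of $M^{d_i}$ along the subscheme in question, so disjointness is preserved. The first congruence also shows that $\delta_i \neq 0$.

For $1 \leq i \leq 2s$, put
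\[
b_i = \frac{\delta_i^2}{\delta_{i-1}\delta_{i+1}}, \qquad a_i = b_i^p.
\]
Thus $b_i$ is a rational section of $M^{-1}$ for odd $i$, and a rational function for even $i$. For $2 \leq i \leq 2s-1$, the third congruence says that $\delta_ib_{i+1} \equiv -\delta_ib_{i-1}$ modulo $\delta_i^p$. As $p$ is odd, $a_{i-1} + a_{i+1}$ is regular near $D_i$. Consequently
\[
\sigma_j := a_2 + a_4 + \cdots + a_{2j} \qquad (0 \leq j \leq s)
\]
is regular outside $D_{2j+1}$.

We need two more coefficients. Choose a section $\xi$ of the appropriate power of $M$ with
\[
\xi \equiv -(\delta_{2s-1}^2\delta_{2s-2}^{-1}\delta_{2s+1}^{-2})^p \pmod{\delta_{2s}^p},
\]
so that $\xi$ has no zero on $D_{2s}$. Put $a_{2s+1} = \xi\delta_{2s+1}^{2p}/\delta_{2s}^p$, a rational section of $M^{-p}$, and $a_{2s+2} = -\sigma_s$. The $a_j$ are regular outside the $D_i$. For each $2 \leq i \leq 2s+1$, the following are regular near $D_i$:
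\begin{equation}
\label{eq:regular}
a_j \ \ (j \neq i \pm 1), \qquad \delta_i^{p}a_{i \pm 1}, \qquad \delta_i^{-2p}a_i, \qquad a_{i-1} + a_{i+1}.
\end{equation}

Finally, set $w = \delta_{2s+1}^p(-\sigma_s,1)^t$. This is a pair of regular sections of $M^{ps(s+1)}$ without a common zero, because $\delta_{2s+1}^p\sigma_s$ has no zero on $D_{2s+1}$. It identifies $M^{-ps(s+1)}$ with a direct summand of $A_0^2$. We let $\vartheta$ be a projector onto this summand.
\smallskip

\noindent{\bf Step 2.} \emph{The undeformed product.} Put $z = \epsilon^py^{-2n}$ and $u_j = e_{21}(a_{2j-1}z)$ for $1 \leq j \leq s+1$, and consider
\begin{equation}
\label{eq:Theta}
\Theta = e_{12}(a_{2s+2})\,u_{s+1}\,e_{12}(a_{2s})\,u_s \cdots e_{12}(a_2)\,u_1.
\end{equation}
Number the factors from the right, so that the $i$-th involves $a_i$. Near $D_i$, only the factors $i-1$ and $i+1$ fail to be regular over $A[1/y]$. The product of the factors $i+1,i,i-1$ is regular there, by \eqref{eq:regular} and the identity
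\[
e_{21}(X_3)e_{12}(X_2)e_{21}(X_1) = \begin{pmatrix} 1+X_1X_2 & X_2 \\ X_1+X_3+X_1X_2X_3 & 1+X_2X_3 \end{pmatrix}
\]
or its transpose. Hence $\Theta \in SL_2(A[1/y])$.

For $1 \leq j \leq s$, let $\Delta_j \subset A_0$ be the ideal $(\delta_{2j-2}\delta_{2j-1}\delta_{2j})$. The factor $u_j$ occurs in the above triple product only for $i = 2j-2,2j-1,2j$, and the poles of the three factors have total order at most $2p$. Therefore the product \eqref{eq:Theta} still has entries in $A[1/y]$ if each $u_j$ is changed by a matrix with entries in $\Delta_j^{2p}A[1/y]$.
\smallskip

\noindent{\bf Step 3.} \emph{The deformation.} For $j \leq s$ we have $u_j = e_{21}(z_j^p)$, where $z_j = b_{2j-1}\epsilon y^{-2n/p}$. For each $1 \leq i \leq h$, put $j = 4(h-i)+1$ and $x = x_i/y^\nu$. The ideals $\Delta_j$ and $\Delta_{j+2}$ are comaximal. Given a large integer $N$, we can thus choose $t \in \Delta_j^N$, $t' \in \Delta_{j+2}^N$ and $\tau,\tau' \in A_0$ with $\tau t^p + \tau't'^{\,p} = 1$. We redefine
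\[
u_j = U\bigl((\sigma_{j-1},0),(0,\tau x),t,z_j\bigr), \qquad u_{j+2} = U\bigl((\sigma_{j+1},\tau t^px),(0,\tau'x),t',z_{j+2}\bigr),
\]
and leave the remaining factors unchanged. Both $\sigma_{j-1}$ and $b_{2j-1}$ are regular outside the zero locus of $\Delta_j$, and their poles do not depend on $N$; the same holds with $j+2$ in place of $j$. By Lemma~\ref{lem:U}(1), for large $N$ these changes are of the kind allowed in Step 2. So the new product $\Theta$ lies in $SL_2(A[1/y])$. We set
\[
\Gamma = \phi_\vartheta(y^n)\,\Theta.
\]

Modulo $(\epsilon)$, the unchanged $u_j$ are trivial, and \eqref{eq:Theta} becomes
\[
\Theta \equiv \tilde u_s \cdots \tilde u_1, \qquad \tilde u_j := e_{12}(-\sigma_{j-1})\,u_j\,e_{12}(\sigma_{j-1}).
\]
For $i$, $j$ and $x$ as above, Lemma~\ref{lem:U}(2) gives $\tilde u_j \equiv \beta(\tau t^px)$ and $\tilde u_{j+2} \equiv \beta(x)\beta(\tau t^px)^{-1}$. Thus $\tilde u_{j+2}\tilde u_{j+1}\tilde u_j \equiv \beta(x_i/y^\nu)$, which proves (1).
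\smallskip

\noindent{\bf Step 4.} \emph{The leading term.} Let $A'$ be the tensor product of $A$ with the fraction field of $A_0$. By Lemma~\ref{lem:U}(3) and the choice of $n_0$, each $y^{2n}u_j$ has entries in $A'$ and is congruent to $a_{2j-1}\epsilon^pE_{21}$ modulo $y$. Therefore the vector
\[
(\alpha_1,\alpha_2)^t := y^{2ns}\,e_{12}(a_{2s})u_s \cdots e_{12}(a_2)u_1\be_1
\]
has entries in $A'$, and
\[
\alpha_1 \equiv \epsilon^{ps}a_1a_2\cdots a_{2s} = \epsilon^{ps}(\delta_{2s}/\delta_{2s+1})^p \pmod y.
\]
Applying the last two factors of \eqref{eq:Theta}, we find
\[
y^{2ns}\Theta\be_1 = \alpha_1\be_1 + (\alpha_2 + a_{2s+1}z\alpha_1)\,\delta_{2s+1}^{-p}\,w.
\]
Since $y^n\phi_\vartheta(y^n) = y^{2n}\vartheta + 1 - \vartheta$ and $\vartheta w = w$, the vector $v := y^{(2s+1)n}\Gamma\be_1$ is
\[
v = \alpha_1(y^{2n}\vartheta + 1 - \vartheta)\be_1 + (y^{2n}\alpha_2 + a_{2s+1}\epsilon^p\alpha_1)\,\delta_{2s+1}^{-p}\,w.
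\]
Its entries lie in $A' \cap A[1/y] = A$, which proves (2). The same formula gives, modulo $y$,
\[
\det(v,w) \equiv \delta_{2s}^p\,\epsilon^{ps}, \qquad \vartheta v \equiv \xi\,\epsilon^{p(s+1)}w.
\]
The vector $w$ vanishes nowhere, and $\delta_{2s}$ and $\xi$ have no common zero. This proves (3).
\end{proof}

\section{Two equations in codimension two}
\label{s:equations}
In this section, $k$ is a field that is not formally real. Sections~\ref{ss:sequences} and \ref{ss:local} prove the following statement, which says that the zero section of a rank $2$ bundle with torsion Euler class is cut out by two equations in a neighborhood of itself. Section~\ref{ss:global} deduces the results in the introduction. For a projective module $P$ of rank $2$, we write $\lambda_{-1}(P) = 1 - [P] + [\wedge^2P]$.

\subsection{A ring of sequences with bounded poles}
\label{ss:sequences}
\begin{thm}
\label{thm:local}
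Let $S$ be a Noetherian $k$-algebra of finite dimension, and let $P$ be a projective $S$-module of rank $2$ such that $\lambda_{-1}(P)$ is torsion in $K_0(S)$. Let $R = \Sym_S P$, with augmentation ideal $R_+$. There are $f_1,f_2 \in R_+$, $u \in 1 + R_+$ and $N \geq 1$ such that $uR_+^N \subset (f_1,f_2)$.
\end{thm}

We keep this notation until the end of Section~\ref{ss:local}, and fix $q \geq 1$ with $q\lambda_{-1}(P) = 0$.

\subsubsection*{The ring $\bA$}
Fix $\kappa > \dim S$. By Serre's theorem, there is a unimodular element $y \in \Sym^\kappa P$. It is non-zero in every fiber, so $Z_N = \Proj (R/y^N)$ is a divisor in the $\pone$-bundle $\Proj R$ that is finite and flat over $S$. In particular, $Z_N$ is affine. Set
\[
A_N = \bigoplus_{i \in \Z} H^0(Z_N,\mathcal O(i)),
\]
so that $\Spec A_N$ is the complement of the zero section in $\Spec R/y^N$. The cohomology of line bundles on $\Proj R$ shows that
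\begin{equation}
\label{eq:highdegree}
R/y^N \longrightarrow A_N \text{ is injective, and is bijective in degrees} \geq N\kappa.
\end{equation}
Since the $Z_N$ are affine, there are exact sequences, graded up to a shift,
\begin{equation}
\label{eq:exact}
0 \longrightarrow A_N \stackrel{y^{N'}}{\longrightarrow} A_{N+N'} \longrightarrow A_{N'} \longrightarrow 0.
\end{equation}
For $x \in A_N$, let $\ord x$ be the least degree of a non-zero homogeneous component of $x$, with $\ord 0 = \infty$.

\begin{defn}
Let $\bA_N$ be the ring of sequences $(x_j)_{j \geq 1}$ in $A_N$ for which $\ord x_j$ is bounded below. Let $\bN_N \subset \bA_N$ be the ideal of sequences with $\ord x_j \to \infty$. We set
\[
\bA = \varprojlim_N \bA_N, \qquad \bN = \varprojlim_N \bN_N, \qquad \bR = \prod_{j \geq 1} R.
\]
\end{defn}

There is a natural homomorphism $\bR \to \bA$. The sequences \eqref{eq:exact} remain exact with $\bA_\bullet$ or $\bN_\bullet$ in place of $A_\bullet$, since one can lift degree by degree. It follows that $\bA/y^N = \bA_N$, that $\bA$ is $y$-adically complete, that $y$ is a non-zero-divisor on both $\bA$ and $\bA/\bN$, and that $\bN \to \bN_1$ is surjective. By completeness, idempotent matrices and isomorphisms of projective modules lift from $\bA_1$ to $\bA$.

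\subsubsection*{An invertible ideal}
Put $B = H^0(Z_1,\mathcal O)$ and $L = H^0(Z_1,\mathcal O(1))$, so that $A_1 = \bigoplus_{i \in \Z}L^i$. For $a \in \Z$, let $\fE^a$ be the $\bA_1$-module of sequences $(x_j)$ in $A_1$ for which $\ord x_j - aj$ is bounded below.

If $\lambda_1,\ldots,\lambda_c$ generate the $B$-module $L$, then their $j$-th powers generate $L^j$. So there are $\mu_{ij} \in L^{-j}$ with $\sum_i \lambda_i^j\mu_{ij} = 1$. It follows that $\prod_j L^j$ is an invertible module over $\prod_j B$, that $\fE := \fE^1$ is its extension of scalars to $\bA_1$, and that $\fE^a$ is the $a$-th power of $\fE$. For $a \geq 1$, the module $\fE^a$ is an ideal contained in $\bN_1$, and its image under each projection $\bA_1 \to A_1$ is the unit ideal.

\begin{lem}
\label{lem:epsilon}
There are an integer $b \geq 1$, an invertible $\bA$-module $M$ generated by two elements, and $\epsilon \in M$ such that $M/yM \cong \fE^{-b}$, $(\epsilon) \subset \bN$, and $(\epsilon)\bA_1 = \fE^b$.
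\end{lem}

\begin{proof}
Let $d = \dim B$. In $K_0(B)$ we have
\[
[L^j] + [L^{-j}] - 2 = ([L]-1)\cdot(1 + [L] + \cdots + [L^{j-1}])(1 - [L^{-j}]).
\]
The class multiplying $[L]-1$ has rank $0$. By Serre's theorem it equals $[F_j] - d$ for a projective module $F_j$ of rank $d$. Bass' theorem then gives isomorphisms
\[
L^j \oplus L^{-j} \oplus F_j \oplus L^{\oplus d} \cong B^{\oplus (d+2)} \oplus (F_j \otimes L).
\]
Each $F_j$ is generated by $2d$ elements, so $\prod_j F_j$ is a finitely generated projective module over $\prod_j B$. Take the product of these isomorphisms and extend scalars to $\bA_1$. Since $L \otimes_B A_1 \cong A_1$, we find that $\fE \oplus \fE^{-1}$ is stably free.

By Proposition~\ref{prop:twogenerators}, some $\fE^{-b}$ with $b \geq 1$ is isomorphic to the image of an idempotent in $M_2(\bA_1)$. Lift this idempotent to $\bA$, and let $M \subset \bA^2$ be its image. The element $1 \in \fE^{-b}$ corresponds to a vector whose entries generate the ideal $\fE^b \subset \bN_1$. Lift these entries to $\bN$ and apply the idempotent to obtain $\epsilon$.
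\end{proof}

\subsubsection*{Loops without poles along the zero section}
The hypothesis on $\lambda_{-1}(P)$ is used only in the next lemma.

\begin{lem}
\label{lem:loop}
Put $r = q\kappa + \dim R + 1$. For every $a \geq \kappa$, there is a matrix $\Phi \in M_r(\bR)$ with $\det \Phi \in y^q\bR^\times$ whose image in $M_r(\bA)$ has the form $y^\pi g$, where $g \in GL_r(\bA)$ and $\pi$ is an idempotent with $\im \pi \otimes_{\bA} \bA_1 \cong (\fE^a)^{\oplus q}$.
\end{lem}

\begin{proof}
For $i \geq \kappa$, consider the $R$-module $G_i = (R/y)_{\geq i} = \bigoplus_{i' \geq i}L^{i'}$. The $S$-module $L^i$ is projective of rank $\kappa$, and $R \otimes_S L^i \to G_i$ is surjective. We claim that the kernel is projective of rank $\kappa$, and that its inclusion has determinant $y$, locally and up to a unit. After a faithfully flat extension of $S$, we may assume that $R = S[X_0,X_1]$ and that $y$ is monic in $X_1$. Then $B = S[\theta]$ with $\theta = X_1/X_0$, and the surjection is the map $B[X_0,X_1] \to B[X_0]$ sending $X_1$ to $\theta X_0$. Its kernel is generated by the non-zero-divisor $X_1 - \theta X_0$, whose norm is $y$. This proves the claim.

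The quotient $(R/y)/G_i$ has a finite filtration whose graded pieces are projective $S$-modules killed by $R_+$. By the Koszul resolution, their classes in $K_0(R)$ are multiples of $\lambda_{-1}(P)$. As $[R/y] = 0$, we get $q[G_i] = 0$.

The $S$-module $(L^i)^{\oplus q}$ is generated by $r$ elements, so we get a surjection $R^r \to R \otimes_S (L^i)^{\oplus q} \to G_i^{\oplus q}$. Its kernel is stably free of rank $r > \dim R$, hence free. We thus have exact sequences
\[
0 \longrightarrow R^r \stackrel{\Phi_i}{\longrightarrow} R^r \longrightarrow G_i^{\oplus q} \longrightarrow 0, \qquad \det \Phi_i \in y^qR^\times.
\]
Put $\Phi = (\Phi_{aj})_{j \geq 1}$. The subset $\prod_j G_{aj} \subset \fE^a$ generates $\fE^a$. We therefore obtain a surjection $\bA_1^r \to (\fE^a)^{\oplus q}$ that kills the columns of $\Phi$. It splits, so its kernel is the kernel of an idempotent, which we lift to $\pi \in M_r(\bA)$. Then $\pi\Phi \equiv 0$ modulo $y$, so $\Phi = y^\pi g$ with $g \in M_r(\bA)$. Since $\det y^\pi = y^q$, the determinant of $g$ is a unit.
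\end{proof}

\subsection{Equations near the zero section}
\label{ss:local}
\begin{proof}[Proof of Theorem~\ref{thm:local}]
The order of the following choices matters.
\smallskip

\noindent{\bf Step 1.} \emph{The constants.} Take $b,M,\epsilon$ from Lemma~\ref{lem:epsilon}, and $r$ from Lemma~\ref{lem:loop}. For this $r$, Theorem~\ref{thm:factor} provides $\rho,\beta,l,\mu,\nu$. For $\beta$ and $\nu$, Theorem~\ref{thm:deform} provides $p$ and $n_0$. Choose $h \geq 1$ so that $n = lh$ is at least $n_0$ and is divisible by $p$. Let $c \geq 0$ be such that $\det(X)^c\rho(X)$ has entries that are polynomials in the entries of $X \in GL_r$. Choose $s \geq 4h$, divisible by $\kappa q\mu$, such that $N_1 := (2s+1)n > qc$.

Theorem~\ref{thm:deform}, applied to $(\bA,y,M,\epsilon)$, now gives an idempotent $\vartheta$ with $L_\vartheta \cong M^{-ps(s+1)}$. Put
\[
a = \frac{bps(s+1)h}{q\mu} \geq \kappa,
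\]
and take $\Phi = y^\pi g$ from Lemma~\ref{lem:loop}. Both $L_\vartheta^h$ and $(\det \im \pi)^\mu$ reduce to $\fE^{aq\mu}$ modulo $y$, so they are isomorphic.
\smallskip

\noindent{\bf Step 2.} \emph{The deformed loop.} By Theorem~\ref{thm:factor}, there are $x_1,\ldots,x_h \in \bA^m$ with
\[
\rho(\Phi) = \rho(g)\,\phi_\vartheta(y^n)\,\beta(x_1/y^\nu)\cdots\beta(x_h/y^\nu).
\]
For these $x_i$, take $\Gamma$ and $v$ from Theorem~\ref{thm:deform}, and multiply both on the left by $\rho(g) \in SL_2(\bA)$. Conclusions (2) and (3) of that theorem still hold. Since $(\epsilon) \subset \bN$, conclusion (1) gives
\[
\Gamma \equiv \rho(\Phi) \pmod{\bN[1/y]}.
\]
Choose $N_2 > qc$ so large that $v' := y^{N_2}\Gamma\be_2$ lies in $\bA^2$, and put $K = N_1 + N_2$. Then $\det(v,v') = y^K$. The matrix $y^{qc}\rho(\Phi)$ has entries in $\bR$, and $y$ is a non-zero-divisor on $\bA/\bN$. Hence every entry of $v$ and of $v'$ is the sum of an element of $y\bR$ and an element of $\bN$.
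\smallskip

\noindent{\bf Step 3.} \emph{Passing to one term of the sequence.} Reduce modulo $y^{K+1}$ and take the $j$-th component, for $j$ so large that the four elements of $\bN$ just mentioned have order at least $(K+1)\kappa$. By \eqref{eq:highdegree}, the images of $v$ and $v'$ in $A_{K+1}^2$ come from vectors $f = (f_1,f_2)^t$ and $f'$ with entries in $R_+$. By the injectivity in \eqref{eq:highdegree},
\[
\det(f,f') = uy^K \quad \text{for some } u \in 1 + yR.
\]
Thus $u \cdot (f_1,f_2,y^K) \subset (f_1,f_2)$.

The $j$-th projection $\bA \to A_1$ kills $y$ and sends $(\epsilon)$ to the unit ideal. By Theorem~\ref{thm:deform}(3), the elements $f_1,f_2$ generate the unit ideal of $A_1$. In other words, $f_1$, $f_2$ and $y$ have no common zero outside the zero section. So $(f_1,f_2,y^K)$ contains a power of $R_+$, and the theorem follows.
\end{proof}

\subsection{Global equations}
\label{ss:global}
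We use Serre's construction \cite{Serre} in the following form. Let $J$ be an ideal of pure height $2$ in a regular ring, such that $J/J^2$ is generated by two elements. Then $J$ is a local complete intersection, $J/J^2$ is free, and $J$ is a quotient of a projective module of rank $2$.

\subsubsection*{Zero sections}
The next result is the first part of Theorem~\ref{thmintro:criterion}.

\begin{thm}
\label{thm:bundle}
Let $X$ be a smooth affine $k$-scheme and $E$ a rank $2$ vector bundle on $X$. The zero section is a set-theoretic complete intersection in the total space of $E$ if and only if $c_2(E)$ is torsion in $CH^2(X)$.
\end{thm}

\begin{proof}
We may assume that $X = \Spec S$ is connected. The cycle of a complete intersection is rationally equivalent to zero. So if the zero section is cut out by two functions, a positive multiple of its class vanishes. Under $CH^2(E) \cong CH^2(X)$, this class is $c_2(E)$.

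Conversely, suppose $c_2(E)$ is torsion, and let $P$ be the module of sections of $E^\vee$. The Chern character of $\lambda_{-1}(P)$ is $c_2(E)\operatorname{td}(E)^{-1} = 0$, so $\lambda_{-1}(P)$ is torsion. With the notation of Theorem~\ref{thm:local}, put $J = (f_1,f_2) + R_+^N$. This ideal defines the zero section as a set and equals $(f_1,f_2)$ near it. So $J/J^2$ is free on $f_1,f_2$, and there is a surjection $Q \to J$ with $Q$ projective of rank $2$. Then $Q/JQ \cong J/J^2$, so $Q$ is free along the zero section.

The scheme $E$ is a retract over $X$ of some $X \times \A^c$. By Lindel's theorem \cite{Lindel}, $Q$ is therefore extended from $S$. Hence $Q$ is free, and $J$ is generated by two elements.
\end{proof}

\subsubsection*{Local complete intersections}
We now prove the second part of Theorem~\ref{thmintro:criterion}.

\begin{thm}
\label{thm:criterion}
Let $X$ be a smooth affine $k$-scheme and $Y \subset X$ a local complete intersection of codimension $2$. If $[Y]$ is torsion in $CH^2(X)$, then $Y$ is a set-theoretic complete intersection. If $Y$ is irreducible, the converse holds.
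\end{thm}

\begin{proof}
For the converse, the cycle of a complete intersection supported on an irreducible $Y$ is a positive rational multiple of the cycle of $Y$, and is rationally equivalent to zero.

Suppose $[Y]$ is torsion. Write $X = \Spec C$, and let $I$ be the ideal of $Y$. We use the $\gamma$-filtration on $K_0 \otimes \Q$ and the Chern character isomorphism onto its associated graded ring \cite{FultonLang}. By assumption, $[\mathcal O_Y] \in K_0(X)_\Q$ has filtration at least $3$. The same is then true of its restriction to $Y$, which is $\lambda_{-1}(I/I^2)$. The Chern character of the latter is $c_2(I/I^2)$ times a unit with constant term $1$. Its degree $2$ part $c_2(I/I^2)$ vanishes, so the whole Chern character vanishes. Thus $\lambda_{-1}(I/I^2)$ is torsion in $K_0(C/I)$.

Let $S$ be the $I$-adic completion of $C$. It is a regular Noetherian ring of finite dimension, and $K_0(S) = K_0(C/I)$. Lift $I/I^2$ to a projective $S$-module $P$ with a surjection $P \to IS$. Apply Theorem~\ref{thm:local} to $P$, and put $J_0 = (f_1,f_2) + R_+^N$. The ring $R/J_0$ is Cohen--Macaulay. Its multiplicity $\ell$ along the zero section is constant over each connected component of $\Spec S$. Replacing $f_1$ by a suitable power over each component, and adjusting $u$ and $N$, we may assume that $\ell$ is constant.

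The surjection $P \to IS$ induces an $S$-algebra homomorphism $\varphi: R \to S$. It maps $R_+$ onto $IS$, and hence $u$ to a unit. The ideal $\varphi(J_0)$ is therefore generated by $\varphi(f_1),\varphi(f_2)$, and lies between $I^NS$ and $IS$. It equals $JS$ for an ideal $J \subset C$ with $I^N \subset J \subset I$, and $J/J^2$ is generated by two elements.

We next compute the cycle of $C/J$. At a generic point of $Y$, viewed as a point of $\Spec R$, the kernel of $\varphi$ is generated by two elements. They form a system of parameters for both of the Cohen--Macaulay rings $R/J_0$ and $R/R_+$, with quotients $C/J$ and $C/I$. The additivity formula for multiplicities shows that the cycle of $C/J$ is $\ell$ times the cycle of $Y$.

By Serre's construction, $\Spec C/J$ is the zero scheme of a section of a rank $2$ vector bundle $E$ on $X$, and $c_2(E) = \ell[Y]$ is torsion. Theorem~\ref{thm:bundle} gives two functions on $E$ that cut out the zero section. Their pullbacks along our section cut out $Y$.
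\end{proof}

Since $CH^2(\A^d_k) = 0$, we obtain Theorem~\ref{thmintro:affine}.

\begin{cor}
\label{cor:affine}
If $I \subset k[X_1,\ldots,X_d]$ is a local complete intersection ideal of height $2$, then $\sqrt{I} = \sqrt{(f_1,f_2)}$ for two polynomials $f_1,f_2$.
\end{cor}

Theorem~\ref{thm:local} can also be iterated, which gives one case of Murthy's question in arbitrary codimension.

\begin{cor}
\label{cor:split}
Let $Y \subset \A^d_k$ be a local complete intersection of codimension $n$ whose conormal bundle is a direct sum of line bundles, one of which is trivial. Then $Y$ is a set-theoretic complete intersection.
\end{cor}

\begin{proof}
Let $I$ be the ideal of $Y$ and $S$ the $I$-adic completion. Write $IS = (f) + I_1 + \cdots + I_{n-1}$, where $I_i$ is a quotient of an invertible module $L_i$. Since $\lambda_{-1}(S \oplus L_1) = 0$, Theorem~\ref{thm:local} shows, as in the previous proof, that $(f) + I_1$ contains two elements $f_1,f'$ generating an ideal with the same radical. Repeat with $(f') + I_2$, and so on. We obtain an ideal $J$ of the polynomial ring with $\sqrt J = \sqrt I$ such that $J/J^2$ is generated by $n$ elements. Such an ideal is generated up to radical by $n$ polynomials, by Boraty\'nski's theorem \cite{Boratynski}.
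\end{proof}

\begin{rem}
\label{rem:hypotheses}
The assumption that $k$ is not formally real enters only in Section~\ref{s:homotopy}, through Theorem~\ref{thm:inputs}(2) and the degree computation in Proposition~\ref{prop:twogenerators}. The restriction to rank $2$ is essential to the method: it is what makes the schemes $Z_N$ affine, so that the constructions of Sections~\ref{s:homotopy} and \ref{s:deform} can be carried out on them. The proof gives no explicit bound for the degrees of the two equations.
\end{rem}

\end{document}
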